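# Exact simulation of the homogeneous Boltzmann equation at a cost bounded uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract**

Monte Carlo simulation is the standard tool for solving the Boltzmann equation of rarefied gases. The available methods either are biased, because they use finitely many particles or truncated collision trees, or have a cost that grows exponentially with time. We show that this trade-off can be removed for the spatially homogeneous equation with hard spheres or variable hard spheres. We construct an algorithm whose output has exactly the law of the solution at time $t$ and whose expected cost is bounded independently of $t$. The initial law may be singular. It is accessed only through its momentum, its energy and a sampler that controls a moment of order greater than two. The expected number of calls to that sampler is $O(e^{-\lambda t})$, where $\lambda$ is the spectral gap of the linearized collision operator, and no exact algorithm can improve this order. The construction combines virtual collisions, signed particles and Bernoulli factories in a subcritical recursion.

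## 1 Introduction

The homogeneous Boltzmann equation describes the law $f_t$ of the velocity of a typical particle in a dilute gas. It is also the collision step of splitting methods for the space-dependent equation, such as direct simulation Monte Carlo (Bird, 1994). There, $t$ is the time step divided by the Knudsen number, so large values of $t$ arise whenever the gas is close to the fluid regime.

The particle collides with independent copies of itself, which suggests a recursive algorithm: each collision partner is produced by a new run. For Maxwellian molecules, whose collision rate is constant, this is the expansion of Wild (1951) as interpreted by McKean (1966). It is exact, but the mean size of the recursion tree is exponential in $t$. The work closest to ours is Fournier (2017), which extends the recursion to hard potentials. Its output is a weighted velocity, its cost bound is again exponential, and it leaves open whether the weights have finite variance. Fournier identifies exponential growth as the main reason why removing the bias does not pay. Terrée et al. (2022) report the same obstacle for their branching estimators.

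Methods that remain affordable at long times give up exactness. Particle systems have a bias that depends on the number of particles, although it can be bounded uniformly in time (Mischler and Mouhot, 2013). Time relaxed methods replace large trees by the equilibrium law (Gabetta et al., 1997; Pareschi and Russo, 2001; Trazzi et al., 2009). Deviational methods approximate the difference from equilibrium by signed particles (Baker and Hadjiconstantinou, 2005; Crestetto et al., 2020). To our knowledge, it has remained open whether exact simulation is possible at a cost that is even polynomial in $t$.

This paper proves that a bounded cost suffices. There are two contributions. The first is an algorithm that returns an unweighted draw from $f_t$ at an expected cost independent of $t$, with no smoothness or closeness to equilibrium required of $f_0$. The second is the optimal order, $e^{-\lambda t}$, of the expected number of samples of $f_0$ that an exact draw requires.

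Section 2 introduces the equation. Section 3 states the main result and builds the algorithm, Section 4 gives the matching lower bound, and Section 5 describes two applications. All proofs are in Appendix A.

## 2 The homogeneous Boltzmann equation

Fix $\gamma\in(0,1]$. Hard spheres correspond to $\gamma=1$ and variable hard spheres to $\gamma<1$. For $v,w\in\mathbb R^3$, let $\sigma_{v,w}$ be the uniform law on the sphere with diameter $[v,w]$. For signed measures $\mu,\mu'$, set

$$Q^+(\mu,\mu')=\iint |v-w|^\gamma\sigma_{v,w}\,\mu(dv)\mu'(dw),\qquad \nu_\mu(v)=\int|v-w|^\gamma\mu(dw),$$

and $Q(\mu,\mu')=Q^+(\mu,\mu')-(\nu_{\mu'}\mu+\nu_\mu\mu')/2$. The equation is

$$\partial_tf_t=Q(f_t,f_t).\tag{1}$$

Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|\mu\|_p=\int\langle v\rangle^p\,d|\mu|$. For $z$ in the support of $\sigma_{v,w}$,

$$|v-w|\le\langle v\rangle\langle w\rangle,\qquad |z|^2\le|v|^2+|w|^2,\qquad \langle z\rangle\le\langle v\rangle\langle w\rangle.\tag{2}$$

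Momentum and energy are taken as known. After a translation and a rescaling, $f_0$ belongs to the set $\mathcal P$ of probability measures with mean zero and $\int|v|^2df_0=3$. The equilibrium is then the standard normal law $M$, and we put $h_t=f_t-M$.

The linearized operator is $L=2Q(M,\cdot)=K-\nu$, where $\nu=\nu_M$. On $L^2(1/M)$ it is self-adjoint and non-positive, $K$ is compact, and there is a spectral gap $\lambda>0$ (Grad, 1963). The null space is spanned by $M$, $v_iM$ and $|v|^2M$. We write $\Pi\mu$ for the element of this space with the mass, momentum and energy of $\mu$. The function $\nu$ has minimum $\nu_*=\nu(0)$, and $\nu(x)/\langle x\rangle^\gamma\to1$ at infinity.

We use the following results of Lu and Mouhot (2012, 2015). For each $f_0\in\mathcal P$, equation (1) has a unique solution that stays in $\mathcal P$, is continuous in $\|\cdot\|_2$ and is continuously differentiable in $\|\cdot\|_0$. For all $t>0$ and $q\ge2$,

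$$\|f_t\|_q\le C_q(1+1/t)^{(q-2)/\gamma},\qquad \|h_t\|_2\le Ce^{-\lambda t}.\tag{3}$$

Here and below, constants are independent of $f_0$ and $t$ unless stated otherwise.

## 3 Exact simulation

### 3.1 Samplers and the main result

We use the real-number model of random variate generation. Arithmetic operations, comparisons, elementary functions and uniform random variables cost one unit each. So does a run of a sampler supplied as input. An algorithm may contain finitely many fixed real constants.

A *sampler* of a signed measure $\mu$, with *weight* $W$ and *amplitude* $a$, returns a random pair $(\zeta,X)$ such that

$$\mathbb E[\zeta\delta_X]=\mu,\qquad |\zeta|\,W(X)\le a.$$

Different runs are independent. The sampler is *positive* if $\zeta\ge0$. When $W=\langle\cdot\rangle^p$ we call it a $(p,a)$-sampler. An *estimator* of a number always means an unbiased one.

Our input is a positive $(k,a)$-sampler of $f_0$ with $k>2$. If $f_0$ has bounded support, ordinary draws with $\zeta=1$ will do. Importance sampling provides one for any computable density of order $O(\langle v\rangle^{-5-\eta})$ with $\eta>0$.

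**Proposition 1.** *Fix $\gamma\in(0,1]$, $k>2$ and $a<\infty$. There are an algorithm and a constant $C=C(\gamma,k,a)$ such that, for every $t\ge0$, every $f_0\in\mathcal P$ and every positive $(k,a)$-sampler of $f_0$:*

*i. the algorithm halts almost surely and its output has law $f_t$;*

*ii. its expected cost is at most $C$;*

*iii. the expected number of runs of the input sampler is at most $Ce^{-\lambda t}$.*

*Proof.* Given in Appendix A.

The algorithm is assembled with three elementary rules.

- **Sums.** Amplitudes add under sums and integrals. Choose a term with probability proportional to its amplitude, and divide $\zeta$ by that probability. Thus a term of amplitude $a'$, inside a sampler of amplitude $a$, is run with probability $a'/a$. Adding a zero term raises the amplitude to any larger value.
- **Products.** Amplitudes multiply under composition. Let $(\zeta,X)$ sample $\mu$ with weight $W$ and amplitude $a$, and let $(\zeta',Z)$ then sample a kernel $J(X,\cdot)$ with amplitude $a'W(X)$. The pair $(\zeta\zeta',Z)$ samples $\mu J$ with amplitude $aa'$. Multilinear expressions are treated in the same way, with independent runs.
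- **Rounding.** One may replace $\zeta$ by $\operatorname{sgn}(\zeta)a/W(X)$ with probability $|\zeta|W(X)/a$, and by zero otherwise.

Lowering an amplitude is harder and requires a Bernoulli factory (Keane and O'Brien, 1994; Nacu and Peres, 2005). The next statement follows from the linear factory of Huber (2016) and holds on any state space.

**Proposition 2.** *Let $\eta\in(0,1)$.*

*i. Suppose that $\mu$ has a positive sampler with weight $W$ and amplitude $a$, and that $\int Wd\mu\le(1-\eta)b$. Then $\mu$ has a positive sampler with amplitude $b$, which runs the original at most $11a/(\eta b)$ times on average.*

*ii. Suppose that $y$ has an estimator in $[-a,a]$, that $-a\le l<u\le a$, and that $l+\eta(u-l)\le y\le u-\eta(u-l)$. Then $y$ has an estimator in $\{l,u\}$, which runs the original at most $[38a/(\eta(u-l))]^2$ times on average.*

*In both cases the cost is at most a constant times one plus the number of runs.*

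*Proof.* Given in Appendix A.

### 3.2 Virtual collisions and short times

Collision rates are unbounded, so no constant-rate clock dominates them. We use uniformization with a state-dependent rate $\Omega$, whose excess is absorbed by virtual jumps. This device appears in Rao and Teh (2012) and Gonçalves et al. (2020) for jump processes, and in Fournier (2017) for collisions. We need a version with signs and killing, for the equation

$$g_t=e^{-\Omega t}g_0+\int_0^te^{-\Omega(t-s)}(g_sJ_s)\,ds.\tag{4}$$

Start a signed particle from a rounded sample of $g_0$. At position $x$, its clock rings at rate $\Omega(x)$. At a ring at time $s$, sample $(\zeta,z)$ from $J_s(x,\cdot)$. With probability $|\zeta|/\Omega(x)$, move to $z$ and multiply the sign by $\operatorname{sgn}\zeta$. Otherwise kill the particle and return zero.

**Proposition 3.** *Suppose that $g_0$ has a $(0,a)$-sampler and that each $J_s(x,\cdot)$ has a $(0,(1-\eta)\Omega(x))$-sampler. Then the particle at time $t$ gives a $(0,a)$-sampler of a solution $g_t$ of (4), with at most $1/\eta$ rings on average. This is the only solution with $\int_0^t\!\int\Omega\,d|g_s|\,ds<\infty$. If $g_0$ and $J$ are non-negative, it is the smallest non-negative solution.*

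*Proof.* Given in Appendix A.

In a weight of order greater than two, a fast particle loses weight on average when it collides, as in the inequalities of Povzner (1962). This provides the killing, and also allows the weight to grow with time.

**Proposition 4.** *Let $k>2$, $q\ge1$ and $a<\infty$. There is a constant $C$ such that a positive $(k,a)$-sampler of $f_0\in\mathcal P$ yields a positive $(k,C)$-sampler of $f_t$ for every $t\in[0,1]$, and a positive $(k+\gamma q,C)$-sampler of $f_1$. Each has expected cost at most $C$.*

*Proof.* Given in Appendix A.

Iterating Proposition 4 gives exact simulation on any bounded time interval, at a cost that depends on the interval.

### 3.3 The algorithm for long times

#### Sampling the linearized flow

The linearized flow decays through cancellation between positive and negative mass. We reproduce this cancellation with one particle, by applying Proposition 2 within the operator splitting of Mouhot (2006) and Gualdani et al. (2017).

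**Proposition 5.** *There are $p>2$, $C_1\ge1$ and operators $S^\circ(t)$, extending $e^{tL}(I-\Pi)$ to measures with $\|\cdot\|_p<\infty$, such that:*

*i. if $\|f_s\|_{p+1}$ is bounded on $[t_0,t]$, then*

$$h_t=S^\circ(t-t_0)h_{t_0}+\int_{t_0}^tS^\circ(t-s)Q(h_s,h_s)\,ds;\tag{5}$$

*ii. $S^\circ(t)\delta_x$ has a $(p,C_1e^{-\lambda t}\langle x\rangle^p)$-sampler of expected cost at most $Ce^{\lambda t/4}$, uniformly in $x$.*

*Proof.* Given in Appendix A.

#### Sampling the last two collisions

To turn signed samples into positive ones, we need a part of $f_t$ with a bounded density. Two successive collisions provide it, an observation used analytically by Abrahamsson (1999) and Lu and Mouhot (2015). Put $P_{s,t}(x)=\exp\{-\int_s^t\nu_{f_r}(x)dr\}$ and $t'=t-T$. Using the mild form of (1) twice gives

$$\begin{aligned}f_t={}&P_{t',t}f_{t'}+\int_{t'}^tP_{s,t}Q^+(f_s,P_{t',s}f_{t'})\,ds\\&+\iint_{t'<r<s<t}P_{s,t}Q^+\big(f_s,P_{r,s}Q^+(f_r,f_r)\big)\,dr\,ds.\end{aligned}\tag{6}$$

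In the last term, velocities $v,w$ collide at time $r$ to produce $x$, which collides with $u$ at time $s$ to produce $z$. Let $U_t$ be the part of this term on which

$$|u|,|v|,|w|,|z|\le R,\qquad |v-w|\ge1/R,\qquad|z-u|\ge1/R,\tag{7}$$

and set $\rho_t=f_t-U_t\ge0$. For the stationary solution we write $M=U_*+\rho_*$. Let $\beta=0.9\,\nu_*$; Lemma 1 in Appendix A shows that $\beta>\lambda$.

**Proposition 6.** *There is $t_*$ with the following property. Let $n\ge1$, $T,R\ge2$ and $t\ge t_*+T$. Suppose that positive $(n+3,b)$-samplers of $f_s$ are given for $s\in[t-T,t]$. Then:*

*i. $\rho_t$ has a positive $(n,\delta)$-sampler of expected cost at most $C$, where $\delta=C(Te^{-\beta T}+T^2R^{-\gamma})$ and $C$ does not depend on $T,R$;*

*ii. $U_t$ has a density, $U_t(z)$ has an estimator bounded by $C'$, and $\inf_{|z|\le R}U_*(z)>0$;*

*iii. given also $(1,\varepsilon)$-samplers of the $h_s$, the difference $U_t(z)-U_*(z)$ has an estimator bounded by $C'\varepsilon$, which makes at most one run of those samplers. Moreover, $|U_t(z)-U_*(z)|\le C'\sup_{t-T\le s\le t}\|h_s\|_1$.*

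*The constant $C'$ and the bounds on the expected costs in ii and iii depend only on $\gamma,n,b,T,R$.*

*Proof.* Given in Appendix A.

#### Sampling $f_t$ and $h_t$

The algorithm consists of two procedures that call each other. The first, $\mathsf F(t)$, is a positive sampler of $f_t$ with fixed amplitude. The second, $\mathsf H(t)$, is a signed sampler of $h_t$ with a small amplitude $\varepsilon_t$.

Procedure $\mathsf H$ uses (5). The quadratic term has amplitude of order $\varepsilon_s^{4/3}$, so it is rarely selected. Procedure $\mathsf F$ uses

$$f_t=[U_*-d_t]+[d_t+U_t-U_*]+\rho_t,\tag{8}$$

where $d_t$ is a constant of order $\varepsilon_t$ and the brackets are densities on $\{|z|\le R\}$. All three terms have positive samplers. The first needs no recursion, and the other two have small amplitudes. Each procedure therefore makes at most $1/2$ of a recursive call on average, whatever the value of $t$. The parameters are chosen in the proof of Proposition 1.

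## 4 Optimality

The bound on the number of input samples in Proposition 1 is sharp up to its constant.

**Proposition 7.** *Let $k>2$ and $a>\|M\|_k$. There is $c=c(\gamma,k,a)>0$ such that any algorithm satisfying part i of Proposition 1 makes at least $ce^{-\lambda t}$ runs on average when its input is the rounded positive $(k,a)$-sampler of $M$.*

*Proof.* Given in Appendix A.

## 5 Applications

Independent runs of the algorithm give an unbiased estimate of $\int\varphi\,df_t$. Root mean square error $\epsilon$ is attained at expected cost $O(1+\operatorname{Var}_{f_t}(\varphi)/\epsilon^2)$, uniformly in $t$. The output carries no weights, so the variance question in Fournier (2017) does not arise.

In the collision step of a splitting scheme, $f_0$ is the normalized empirical law of velocities $v_1,\dots,v_N$. Choosing $i$ with probability proportional to $\langle v_i\rangle^k$ gives a positive $(k,\|f_0\|_k)$-sampler. Given a bound on this moment, $N$ independent exact draws from the evolved law cost $O(N)$, uniformly in the time step and the Knudsen number. The splitting and resampling errors of the surrounding scheme remain.

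## 6 Conclusions

Exact simulation of the homogeneous Boltzmann equation does not require a collision tree that grows with time. For hard spheres and variable hard spheres, a recursion of bounded mean size suffices, and it consults the initial law at the optimal rate.

The result concerns complexity. The constants have not been optimized, and no claim is made about practical running times. Maxwellian molecules and kernels without angular cutoff are not covered, since the proof uses both the production of moments and finite collision rates.

## Appendix A - Proofs

If $\int Wd|\mu|\le a$, a random pair satisfying the definition of a sampler exists, whether or not it can be computed. We call it an *ideal* sampler. Ideal samplers are used only in proofs.

### Three lemmas

**Lemma 1.** *We have $\lambda<\beta<\nu_*$, and $\lambda$ is an eigenvalue of $-L$.*

*Proof.* The function $g(v)=v_1(|v|^2-5)$ is orthogonal to $1,v_i,|v|^2$ in $L^2(M)$, and $\int g^2dM=10$. Let $v,w$ be independent with law $M$. Put $V=(v+w)/2$ and $r=|v-w|$, and let $\omega,\omega'$ be the directions of the relative velocity before and after a collision. These four variables are independent.

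The collision changes $g(v)+g(w)$ by $\Delta=r^2(\omega_1'\omega'-\omega_1\omega)\cdot V$. Since $V\sim N(0,I/2)$ and $\mathbb E|\omega_1'\omega'-\omega_1\omega|^2=4/9$,

$$10\lambda\le-\int gL(gM)=\tfrac14\mathbb E[r^\gamma\Delta^2]=\tfrac1{18}\mathbb E\,r^{4+\gamma}=\tfrac1{18}2^{2+\gamma/2}(3+\gamma)(5+\gamma)\nu_*.$$

Thus $\lambda\le0.76\,\nu_*$. By compactness of $K$, the essential spectrum of $-L$ is $[\nu_*,\infty)$, so $\lambda$ is an eigenvalue. □

Part ii of the next lemma is a form of the representation of Carleman (1933).

**Lemma 2.** *Fix $u\in\mathbb R^3$.*

*i. The measure $Q^+(\delta_u,\delta_x)$ gives mass at most $\eta^\gamma$ to the cap $\{|z-u|<\eta\}$.*

*ii. Let $\mu\ge0$, and suppose that its image under $x\mapsto x\cdot\omega$ has a density $\mu_\omega$ for every unit vector $\omega$. Then, with $\omega=(z-u)/|z-u|$,*

$$\mu(dx)\,Q^+(\delta_u,\delta_x)(dz)=\frac{\mu_\omega(z\cdot\omega)}{\pi|z-u|}\,|u-x|^{\gamma-1}\,\mu(dx\mid x\cdot\omega=z\cdot\omega)\,dz.$$

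*On the conditioning plane, $|u-x|\ge|z-u|$.*

*Proof.* Under $\sigma_{u,x}$, the ratio $|z-u|^2/|x-u|^2$ is uniform on $[0,1]$. The cap therefore has mass $|u-x|^\gamma\min(1,\eta^2/|u-x|^2)\le\eta^\gamma$.

The same fact and axial symmetry show that $|u-x|\sigma_{u,x}$ is the image of $|y|\,d\omega/(2\pi)$ under $\omega\mapsto u+y\omega$, where $y=(x-u)\cdot\omega$. Integrate against $\mu$ and disintegrate in $y$. The map $(y,\omega)\mapsto z$ is two-to-one with Jacobian $y^2$, which gives ii. □

**Lemma 3.** *Consider procedures, indexed by $\alpha$, that may call one another. Each is intended to be a sampler with a specification for which an ideal sampler exists. Suppose that, whenever its calls are answered by correct samplers, procedure $\alpha$ is correct and*

$$\mathbb E\Big[\text{own cost}+\sum_{\text{calls }\alpha'}V(\alpha')\Big]\le V(\alpha)<\infty.$$

*Then the recursive procedures halt almost surely, are correct, and have expected total cost at most $V(\alpha)$. If the inequality also holds for $V'$, with input runs counted in place of cost, then $V'$ bounds the expected total number of input runs.*

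*Proof.* Answer all calls at depth $j$ by ideal samplers, free of charge. By induction, the truncated procedure is correct and obeys the stated bounds. Every procedure costs at least one unit, so depth $j$ is reached with probability at most $V(\alpha)/j$. Off that event, the truncated and true recursions coincide. Let $j\to\infty$, using bounded convergence for the output and monotone convergence for the counts. □

### Proof of Proposition 2

Huber (2016) proves the following. Given $c>1$ and a coin of unknown bias $\theta$ with $c\theta\le1-\eta$, a coin of bias $c\theta$ can be generated with at most $9.5c/\eta$ flips on average. His algorithm does a bounded amount of work per flip.

For i, the case $b\ge a$ is the rule for sums. If $b<a$, a rounded run is non-zero with probability $\theta=\int Wd\mu/a$. Generate a coin of bias $\theta a/b$, and return zero on tails. On heads, make fresh rounded runs until one is non-zero, at $X$ say, and return $(b/W(X),X)$. The mean output is $\mu$, and the second stage uses at most $a/b$ runs on average.

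For ii, let $\theta,l',u'\in[1/4,3/4]$ be the images of $y,l,u$ under $s\mapsto(s+2a)/(4a)$, and put $d=u'-l'$. One run gives a coin of bias $\theta$. A first factory gives bias $\theta/u'$, and hence, by complementation, $(u'-\theta)/u'$. A second gives bias $(u'-\theta)/d$. Each uses at most $9.5/(\eta d)$ flips of its input on average. Return $l$ on heads and $u$ on tails. □

### Proof of Proposition 3

Each ring kills the particle with conditional probability at least $\eta$, so the mean number of rings is at most $1/\eta$. Conditioning on their number identifies the mean output with the Picard series of (4). This series converges absolutely and satisfies $\int_0^t\!\int\Omega\,d|g_s|\,ds\le a/\eta$. In the non-negative case, its partial sums lie below every non-negative solution.

If $d$ is the difference of two solutions in the stated class, integrating (4) against $\Omega$ and over time gives

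$$\int_0^t\!\!\int\Omega\,d|d_s|\,ds\le\int_0^t\|d_sJ_s\|_0\,ds\le(1-\eta)\int_0^t\!\!\int\Omega\,d|d_s|\,ds.$$

Hence $d=0$. □

### Proof of Proposition 4

**A drift inequality.** Let $\chi(x,w)$ equal $2$, $1$ or $0$ according as $|w|$ is smaller than, equal to or larger than $|x|$. By symmetry, $Q^+(f_s,f_s)=f_sG_s$, where

$$G_s(x,\cdot)=\int\chi(x,w)|x-w|^\gamma\sigma_{x,w}\,f_s(dw).$$

Choose $\kappa>0$ with $q\kappa+4/(k+2)<1$, and set $W_s(x)=\langle x\rangle^k(1+\kappa s\langle x\rangle^\gamma)^q$. With $y=\langle z\rangle/\langle x\rangle$,

$$W_s(z)/W_s(x)\le y^k\max(1,y)^q,\qquad 0\le\partial_s\log W_s(x)\le q\kappa\langle x\rangle^\gamma.$$

When $\chi>0$ we have $y\le\sqrt2$ and $|x-w|\le2|x|$. As $|x|\to\infty$, the law of $y^2$ under $\sigma_{x,w}$ tends to the uniform law on $[0,1]$, uniformly for bounded $w$. Also, $f_s(|w|>\ell)\le3/\ell^2$. Therefore, uniformly in $s$ and $f_0$,

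$$\limsup_{|x|\to\infty}\frac{G_sW_s(x)}{\langle x\rangle^\gamma W_s(x)}\le\frac4{k+2},\qquad\liminf_{|x|\to\infty}\frac{\nu_{f_s}(x)}{\langle x\rangle^\gamma}\ge1.$$

It follows that, for some $c_0,C_0>0$,

$$G_sW_s/W_s+\partial_s\log W_s-\nu_{f_s}\le C_0-2c_0\langle x\rangle^\gamma.\tag{9}$$

Put $b=ae^{C_0}$ and $\Omega=C_0+b\langle x\rangle^\gamma$. The measure $g_s=e^{-C_0s}W_sf_s$ solves (4) with

$$J_s(x,dz)=G_s(x,dz)\frac{W_s(z)}{W_s(x)}+\big[b\langle x\rangle^\gamma-\nu_{f_s}(x)+\partial_s\log W_s(x)\big]\delta_x(dz).$$

This kernel is non-negative, because $\nu_{f_s}\le2\langle x\rangle^\gamma$ and $a\ge\|f_0\|_2=4$. By (9), its mass is at most $(1-2\eta)\Omega(x)$, where $\eta=c_0/(b+C_0)$.

**Identification of the solution.** Let $\tilde g\le g$ be the solution given by Proposition 3 with ideal samplers. Set $d_s=e^{C_0s}(g_s-\tilde g_s)/W_s$. Then $0\le d_s\le f_s$ and $\partial_sd_s=d_sG_s-\nu_{f_s}d_s$.

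By (3), we may test this equation against $\langle x\rangle^2$ for $s>0$. The mean of $\langle z\rangle^2$ under $\sigma_{x,w}$ is $(\langle x\rangle^2+\langle w\rangle^2)/2$, so

$$\frac{d}{ds}\|d_s\|_2\le\iint_{|w|\le|x|}|x-w|^\gamma\langle w\rangle^2f_s(dw)\,d_s(dx)\le8\|d_s\|_2.$$

Since $\tilde g_s\ge e^{-\Omega s}g_0$ and $\|f_s\|_2=\|f_0\|_2$, Fatou's lemma gives $\|d_s\|_2\to0$ as $s\to0$. Gronwall's lemma now gives $g=\tilde g$. In particular, $\|g_s\|_0\le a$.

**The recursion.** Suppose that positive $(0,a)$-samplers of $g_s$ are available for $s<t\le1$. They give positive $(k,b)$-samplers of $f_s$. From a sample $(\zeta,w)$ of $f_s$ and a draw $z\sim\sigma_{x,w}$, we obtain a positive sampler of the first term of $J_s(x,\cdot)$.

For the second term, replace $\nu_{f_s}(x)$ by $\zeta|x-w|^\gamma$, which is at most $b\langle x\rangle^\gamma$. The total amplitude is $O(\Omega(x))$. Proposition 2.i lowers it to $(1-\eta)\Omega(x)$, with at most a constant $c$ of calls on average. Proposition 3 then gives a positive $(0,a)$-sampler of $g_t$, whose expected own cost is at most a constant $C$.

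Rings have mean intensity $m(s)=a^{-1}\int\Omega\,dg_s$, and $\int_0^1m\le1/\eta$. Lemma 3 therefore applies with

$$V(t)=C\exp\Big(c\int_0^tm\Big)\le Ce^{c/\eta}.$$

Finally, $W_t\ge\langle x\rangle^k$ and $W_1\ge\kappa^q\langle x\rangle^{k+\gamma q}$, which gives both samplers. □

### Proof of Proposition 5

**Splitting.** The kernel of $K$ is $K^+-K^-$, where $K^+(x,\cdot)=2Q^+(\delta_x,M)$ and $K^-(x,dz)=|x-z|^\gamma M(dz)$. Choose $\theta>0$ with $(1-\theta)\nu_*>\beta$, and then $p>2$ with $4/(p+2)<\theta$. By (2) and dominated convergence,

$$\frac1{\nu(x)\langle x\rangle^p}\int(K^++K^-)(x,dz)\langle z\rangle^p\longrightarrow\frac4{p+2}\qquad(|x|\to\infty).$$

Let $A$ be the restriction of $K$ to $\{|x|,|z|\le R_0,\ |z-x|\ge1/R_0\}$. Let $B^\pm$ be the restrictions of $K^\pm$ to the complement, and put $B=B^+-B^-$. For bounded $x$, the region $|z|>R_0$ contributes $O(1/R_0)$ to the last integral. The region $|z-x|<1/R_0$ contributes $O(R_0^{-\gamma})$, by Lemma 2.i. We may thus fix $R_0$ so that, for all $x$,

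$$\int(B^++B^-)(x,dz)\langle z\rangle^p\le\theta\,\nu(x)\langle x\rangle^p.\tag{10}$$

By Lemma 2.ii with $\mu=M$, the kernel $A$ has a bounded density $A(x,z)$ with a bounded estimator. The estimator only requires a Gaussian draw on a plane. Below, $A$ also denotes the operator $\mu\mapsto\mu A$.

**The dissipative part.** Take a positive $(1,b)$-sampler of $M$ and put $\Omega=b\langle x\rangle^\gamma$. In terms of $g_s=e^{\beta s}\langle x\rangle^p\mu_s$, the equation $\partial_s\mu=\mu B-\nu\mu$ becomes (4) with $J=J^+-J^-$, where

$$J^+=B^+\langle z\rangle^p/\langle x\rangle^p+(\Omega+\beta-\nu)\delta_x,\qquad J^-=B^-\langle z\rangle^p/\langle x\rangle^p.$$

Regard $(J^+,J^-)$ as a positive measure on $\mathbb R^3\times\{+,-\}$. The law $M$ has positive samplers in every polynomial weight, by importance sampling from $N(0,2I)$. Hence, by (2), this measure has a positive sampler of amplitude $O(\Omega)$. By (10), its mass is at most $\Omega+\beta-(1-\theta)\nu\le(1-2\eta)\Omega$ for some $\eta>0$.

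Propositions 2.i and 3 now give solution operators $S_B(t)$. The measure $S_B(t)\delta_x$ has a $(p,e^{-\beta t}\langle x\rangle^p)$-sampler of bounded expected cost, and $\int_0^\infty\|S_B(s)\mu\|_{p+\gamma}ds\le C\|\mu\|_p$.

**The full flow.** With $*$ denoting convolution in time, define $S=\sum_{j\ge0}S_B*(AS_B)^{*j}$. Then

$$S=S_B+S_B*AS=S_B+S*AS_B.\tag{11}$$

The $j$-th term, applied to $\delta_x$, has amplitude $\langle x\rangle^p(Ct)^j/j!$ and expected cost $O(1+j)$. So $S(t)\delta_x$ has a $(p,e^{Ct}\langle x\rangle^p)$-sampler of expected cost $O(1+t)$.

Suppose that $\partial_s\mu=L\mu+\phi$, with $\|\mu_s\|_{p+\gamma}$ and $\|\phi_s\|_p$ bounded. The uniqueness in Proposition 3 gives $\mu=S_B\mu_0+S_B*(A\mu+\phi)$, and iteration gives $\mu=S\mu_0+S*\phi$. In particular, $S(t)=e^{tL}$ on $L^2(1/M)$, since that norm dominates every $\|\cdot\|_q$ up to a constant.

The time integrability of $\|S(s)\mu\|_{p+\gamma}$ justifies conservation of mass, momentum and energy. Hence $\Pi S=S\Pi=\Pi$, and $S^\circ=S(I-\Pi)$ has the semigroup property. Since $\partial_sh=Lh+Q(h,h)$ and $\Pi h=\Pi Q(h,h)=0$, part i follows.

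The operator $A$ maps finite measures boundedly into $L^2(1/M)$. Applying $I-\Pi$ to the last expression in (11) therefore gives

$$\|S^\circ(t)\mu\|_p\le C\Big(e^{-\beta t}+\int_0^te^{-\lambda(t-s)}e^{-\beta s}ds\Big)\|\mu\|_p\le Ce^{-\lambda t}\|\mu\|_p.\tag{12}$$

**Cancellation.** Suppose that, for all $s\le t$ and all $x$, the measure $S^\circ(s)\delta_x$ has a $(p,\alpha e^{-\lambda s}\langle x\rangle^p)$-sampler of expected cost at most $c$, where $\alpha,c\ge1$.

The density of $AS^\circ(s)\delta_x$ at $z$ then has an estimator of size $O(\alpha e^{-\lambda s}\langle x\rangle^p)$. By (12), its true absolute value is at most $Ce^{-\lambda s}\langle x\rangle^p$. Proposition 2.ii gives an estimator bounded by twice this last quantity, at expected cost $O(\alpha^2c)$. Draw $z$ uniformly in the ball of radius $R_0$ and use

$$S^\circ(t)\delta_x=S_B(t)(I-\Pi)\delta_x+\int_0^tS_B(t-s)AS^\circ(s)\delta_x\,ds.$$

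Here $\Pi\delta_x$ is $M$ times a polynomial with coefficients $O(\langle x\rangle^2)$. Since $\beta>\lambda$, we obtain a $(p,C_1e^{-\lambda t}\langle x\rangle^p)$-sampler of expected cost $O(\alpha^2c)$, with $C_1\ge1$ independent of $t$, $\alpha$ and $c$.

We use this construction twice. Fix $\tau>0$ with $C_1\le e^{\lambda\tau/10}$. For times up to $\tau$, apply it to the series sampler; the cost is bounded. Composing $\lceil s/\tau\rceil$ such steps samples $S^\circ(s)\delta_x$ with amplitude $C_1e^{\lambda s/10}e^{-\lambda s}\langle x\rangle^p$ and expected cost $O(1+s)$.

Now apply the construction again, with $\alpha=C_1e^{\lambda t/10}$ and $c=O(1+t)$. The resulting cost is $O((1+t)e^{\lambda t/5})$, which proves ii. □

### Proof of Proposition 6

**Survival factors.** Since $h_s$ has mass zero and $\big||x-w|^\gamma-|x|^\gamma\big|\le|w|^\gamma$, we have $|\nu_{h_s}|\le\|h_s\|_1$. By (3), there are $t_*$ and $c>0$ such that $\nu_{f_s}(x)-\beta\ge c\langle x\rangle^\gamma$ for all $s\ge t_*$.

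The number $(\nu_{f_r}(x)-\beta)/(2b\langle x\rangle^\gamma)$ thus lies in $[c/(2b),1/2]$, and it has an estimator in $[-1,1]$. Proposition 2.ii gives a coin with this bias at bounded expected cost.

Flip this coin at the successive points $r$ of a Poisson process of rate $2b\langle x\rangle^\gamma$ on $[s,s']$. Return zero at the first head, and return $e^{-\beta(s'-s)}$ if there is none. This estimates $P_{s,s'}(x)$. The mean number of flips is at most $2b/c$, whatever $x,s,s'$ are.

**Part i.** By (2), the first two terms of (6) have positive samplers in the weight $\langle z\rangle^n$, with amplitudes $be^{-\beta T}$ and $b^2Te^{-\beta T}$.

In the third term, put $Y=\langle u\rangle\langle v\rangle\langle w\rangle$. Each of $\langle z\rangle$, $|v-w|^\gamma$ and $|u-x|^\gamma$ is at most $Y$. Split the complement of (7) according to the first condition that fails.

- If one of the four speeds exceeds $R$, then $Y>R$. The two rates times $\langle z\rangle^n$ are at most $Y^{n+3}/R$.
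- If $|v-w|<1/R$, the same product is at most $R^{-\gamma}Y^{n+1}$.
- If $|z-u|<1/R$, draw $z$ uniformly from that cap and use its mass in place of $|u-x|^\gamma$. By Lemma 2.i, the product is again at most $R^{-\gamma}Y^{n+1}$.

Each piece has amplitude at most $b^3T^2R^{-\gamma}$. A run needs at most three velocity samples and two survival factors, so its expected cost is bounded independently of $T$ and $R$.

**Part ii.** Apply Lemma 2.ii to $\mu=|v-w|\sigma_{v,w}$. Here $\mu_\omega$ is the indicator of an interval. The conditional law is the uniform law $\Gamma$ on the circle in which the sphere meets the plane through $z$ orthogonal to $z-u$. Set $\Gamma=0$ if they do not meet. Then $U_t(z)$ is the integral of

$$\mathbf 1_{(7)}\,\frac{(|v-w|\,|u-x|)^{\gamma-1}}{\pi|z-u|}\,P_{r,s}(x)P_{s,t}(z)\tag{13}$$

against $\Gamma(dx)f_s(du)f_r(dv)f_r(dw)\,dr\,ds$. The fraction is at most $R^3$ on (7), which gives a bounded estimator.

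For $f=M$, the integrand is bounded below on (7). Fix $|z|\le R$ and consider the triples $(u,v,w)$ in the open ball of radius $R$ such that $|z-u|>1/R$, $|v-w|>1/R$, and $v,w$ lie strictly on opposite sides of the plane. For these triples $\Gamma\ne0$.

They form a non-empty open set, because the plane meets the open ball unless $|z|=R$ and $z-u$ is parallel to $z$. The $M^{\otimes3}$-measure of this set is therefore positive, and it is lower semicontinuous in $z$ by Fatou's lemma. Compactness gives the lower bound.

**Part iii.** The integral defining $U_t(z)$ has five factors that depend on $f$. Replace them one at a time by their stationary versions. For the survival factors use

$$P_{s,s'}(x)-e^{-\nu(x)(s'-s)}=-\int_s^{s'}P_{s,r}(x)\,\nu_{h_r}(x)\,e^{-\nu(x)(s'-r)}dr.$$

This writes $U_t(z)-U_*(z)$ as five integrals, each with exactly one factor linear in $h$. On (7) we have $|x|\le\sqrt2R$ and $|z|\le R$. Hence that factor has amplitude $O(\varepsilon)$, and all the others have bounded samplers or estimators. This gives the required estimator. Using ideal samplers of the $h_s$ gives the last inequality. □

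### Proof of Proposition 1

Take $p$ and $C_1$ from Proposition 5. Put $n=p+3$ and $b_0=2\sup\{\|f_t\|_n:t\ge1,\ f_0\in\mathcal P\}$. We will choose $T$, $R$, $\varepsilon$ and $t_0$, in this order. Set

$$\varepsilon_t=\varepsilon e^{-\lambda(t-t_0)/2},\qquad t_1=t_0+T+1.$$

The specifications are as follows:

- $\mathsf F(t)$, for $t\ge1$, is a positive $(n,b_0)$-sampler of $f_t$;
- $\mathsf H(t)$, for $t\ge t_0$, is a $(p,\varepsilon_t)$-sampler of $h_t$;
- $\mathsf H_0$ is a $(p,\varepsilon/(2C_1))$-sampler of $h_{t_0}$.

By Proposition 4, $\mathsf F(s-1)$ yields a positive $(n+3,b)$-sampler of $f_s$ with a bounded mean number of calls. Neither this bound nor $b$ depends on the four parameters. We use these samplers whenever Proposition 6 is applied, enlarging $b$ so that $M$ has one too.

**Step 1: $\mathsf F(t)$ for $1\le t\le t_1$.** Iterate Proposition 4 from the input sampler. End with a step of length one, which gives the weight $\langle\cdot\rangle^n$. Then adjust the amplitude to $b_0$ by Proposition 2.i. This makes no calls to $\mathsf F$ or $\mathsf H$, and its expected cost is bounded in terms of $\gamma,k,a,t_1$.

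**Step 2: $\mathsf F(t)$ for $t>t_1$.** Let $m=\inf_{|z|\le R}U_*(z)$ and $d_t=C'\varepsilon_{t-T}$, with $C'$ from Proposition 6. Require $C'\varepsilon\le m/2$.

The first bracket in (8) then lies in $[m/2,C']$. Propositions 6.ii and 2.ii give it an estimator in $\{0,2C'\}$ that uses only samples of $M$. By Proposition 6.iii, the second bracket has an estimator in $[0,2d_t]$.

Draw $z$ uniformly in the ball of radius $R$. The three terms of (8) then have positive samplers in the weight $\langle z\rangle^n$, with amplitudes $O(1)$, $O(\varepsilon_t)$ and $\delta$. Add them, and adjust the amplitude to $b_0$ by Proposition 2.i with $\eta=1/2$. A term of amplitude $a'$ is run at most $22a'/b_0$ times on average.

The expected own cost is therefore bounded. The mean numbers of calls are at most

$$C\delta+C''\varepsilon\ \text{ to }\mathsf F,\qquad C''\varepsilon_t\ \text{ to }\mathsf H.$$

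Calls to $\mathsf F$ have times in $[t-T-1,t]$, and calls to $\mathsf H$ have times in $[t-T,t]$. The constant $C$ is independent of all four parameters, and among them $C''$ depends only on $T$ and $R$. Since $\beta>\lambda$, we can choose $T$, then $R$, then $\varepsilon$, so that

$$C\delta\le\tfrac18e^{-\lambda(T+1)},\qquad C''\varepsilon\le\tfrac18e^{-\lambda(T+1)}.\tag{14}$$

**Step 3: $\mathsf H(t)$.** With $\ell=\varepsilon_s^{-1/3}$, write

$$h_s=h_s\mathbf 1_{\langle v\rangle\le\ell}+(f_s-M)\mathbf 1_{\langle v\rangle>\ell}.$$

Use $\mathsf H(s)$ for the first term, and $\mathsf F(s)$ and a sampler of $M$ for the second. In the weight $\langle v\rangle^{p+1}$, the amplitude is $\ell\varepsilon_s+C\ell^{-2}=O(\varepsilon_s^{2/3})$.

By (2), $Q(\delta_v,\delta_w)$ has a $(p,2\langle v\rangle^{p+1}\langle w\rangle^{p+1})$-sampler. Thus $Q(h_s,h_s)$ has a $(p,C_2\varepsilon_s^{4/3})$-sampler that makes at most two calls, both at time $s$. The constant $C_2$ is independent of the four parameters.

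Now sample (5), using $\mathsf H_0$ and Proposition 5.ii. Divided by $\varepsilon_t$, the amplitudes of the initial term and of the term at time $s$ are

$$\tfrac12e^{-\lambda(t-t_0)/2}\qquad\text{and}\qquad C_1C_2\,e^{-\lambda(t-s)/2}\varepsilon_s^{1/3}\,ds.\tag{15}$$

Decrease $\varepsilon$ so that

$$C_1C_2\int_{t_0}^\infty\varepsilon_s^{1/3}ds=6C_1C_2\varepsilon^{1/3}/\lambda\le1/4.\tag{16}$$

The total in (15) is then at most $3/4$. Select the terms with the probabilities (15), and return zero otherwise. This gives amplitude $\varepsilon_t$, with at most $1/2$ of a recursive call on average. The expected cost of applying $S^\circ$ is bounded, because the factors $e^{-\lambda(t-s)/2}$ outweigh the costs $Ce^{\lambda(t-s)/4}$.

**Step 4: $\mathsf H_0$ and $t_0$.** Put $\varepsilon'=\varepsilon/(2C_1)$. Apply Proposition 6 with new parameters $T',R'$, chosen so that the corresponding $\delta$ is at most $\varepsilon'/4$. For these parameters,

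$$h_{t_0}=\rho_{t_0}-\rho_*+(U_{t_0}-U_*).$$

Let $\xi=\varepsilon'/(4\langle R'\rangle^p\operatorname{vol}\{|z|\le R'\})$. By (3) and Proposition 6.iii, we have $|U_{t_0}-U_*|\le\xi$ for all sufficiently large $t_0\ge t_*+T'+2$, uniformly in $f_0$.

Propositions 6.ii and 2.ii give this difference an estimator bounded by $2\xi$, and hence a $(p,\varepsilon'/2)$-sampler. Adding the two remainders gives $\mathsf H_0$. It uses only the procedures of Step 1, and its expected cost is bounded.

By (3), $\|h_t\|_p\le\|h_t\|_0^{1/2}\|h_t\|_{2p}^{1/2}\le Ce^{-\lambda t/2}$ for $t\ge1$. We take $t_0$ large enough that this is at most $\varepsilon_t$ for all $t\ge t_0$. Ideal samplers then exist for every specification.

**Step 5: termination and cost.** Include the cost of $\mathsf H_0$ in the own cost of $\mathsf H(t)$. All expected own costs are bounded by one constant $C_3$. By (14) and (16), every procedure makes at most $1/2$ of a recursive call on average. Lemma 3, with $V=2C_3$, shows that the procedures halt, are correct, and have bounded expected cost.

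To count input runs, put $N=C_3e^{\lambda(T+1)}$ and

$$V'(\mathsf F(t))=Ne^{-\lambda(t-t_0)},\qquad V'(\mathsf H(t))=Ne^{-\lambda(t-t_0)/2}.$$

We check the inequality of Lemma 3 in the three cases.

- In Step 1 it holds because $V'\ge C_3$.
- In Step 2, by (14), its left side is at most $(\tfrac14+C''\varepsilon e^{\lambda T/2})V'(\mathsf F(t))\le V'(\mathsf F(t))$.
- In Step 3, by (15) and (16), its left side is at most

$$\tfrac12Ne^{-\lambda(t-t_0)/2}+2C_1C_2\int_{t_0}^te^{-\lambda(t-s)/2}\varepsilon_s^{1/3}\,Ne^{-\lambda(s-t_0)/2}ds\le V'(\mathsf H(t)).$$

Thus $\mathsf F(t)$ makes $O(e^{-\lambda t})$ input runs on average.

**Step 6: the output.** For $t\ge1$, run $\mathsf F(t)$ and accept $X$ with probability $\zeta/b_0$. Repeat until acceptance. A trial accepts a point in $dx$ with probability $f_t(dx)/b_0$. The accepted point therefore has law $f_t$, and the mean number of trials is $b_0$. For $t<1$, do the same with the sampler of Proposition 4. Wald's identity gives ii and iii. □

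### Proof of Proposition 7

By Lemma 1, there is $\psi$ of norm one in $L^2(M)$ with $L(\psi M)=-\lambda\psi M$. The six functions $1,v_i,|v|^2,\psi$ are linearly independent, and bounded functions are dense in $L^2(M)$. Hence some bounded $g$ is orthogonal to the first five and not to $\psi$. The spectral theorem gives

$$\|g\|_\infty\,\|e^{tL}(gM)\|_0\ge\int g\,e^{tL}(gM)\ge\Big(\int g\psi\,dM\Big)^2e^{-\lambda t}.\tag{17}$$

For small $\vartheta>0$, the law $f_0=(1+\vartheta g)M$ belongs to $\mathcal P$ and has $\|f_0\|_k\le a$. The moments $\|f_s\|_{p+3}$ are bounded uniformly in $s$ and $\vartheta$. This follows from Proposition 4, applied to an ideal sampler, for $s\le1$, and from (3) afterwards. By (2) and interpolation,

$$\|Q(h_s,h_s)\|_p\le2\|h_s\|_{p+1}^2\le C\|h_s\|_p^{4/3}.$$

Fix $t$. Since $\|h_s\|_p$ is bounded, (5), (12) and Gronwall's lemma give $\|h_s\|_p=O(\vartheta)$ on $[0,t]$. A second use of (5) gives, as $\vartheta\to0$,

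$$\|h_t-\vartheta e^{tL}(gM)\|_0=O(\vartheta^{4/3}).$$

The rounded positive $(k,a)$-samplers of $M$ and $f_0$ can be coupled so that each run differs with probability at most $\vartheta\|gM\|_k/a$. Run the algorithm on both inputs with the same internal randomness. If $N_t$ is its mean number of runs on input $M$, the outputs differ with probability at most $N_t\vartheta\|gM\|_k/a$. Their laws are $M$ and $f_t$, so

$$\|h_t\|_0\le2N_t\,\vartheta\,\|gM\|_k/a.$$

Divide by $\vartheta$, let $\vartheta\to0$, and apply (17). This gives $N_t\ge ce^{-\lambda t}$. □
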